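\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Periodic exceptional domains]{Periodic exceptional domains: from the cylinder to the ball through the Alt--Caffarelli cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire, axially symmetric, periodic solutions of
$$\Delta u=0 \ \text{ in } \{u>0\},\qquad |\nabla u|=1 \ \text{ on } \partial\{u>0\},$$
in $\R^N$, $N\ge3$. Earlier constructions are small perturbations of the exterior of a cylinder. We show that a continuum of solutions leaves the cylinder at the critical period and ends at the exterior of a ball as the period tends to infinity. Along it the zero set is a smooth undulating solid, a row of smooth compact bodies, or a chain with conical points of Alt--Caffarelli type. All three cases occur, with every neck ratio in the first and every spacing ratio in the second. Rescaling near the conical points gives two smooth entire solutions asymptotic to the Alt--Caffarelli cone in every dimension $N\ge3$. The continuum is obtained from a topological limit of continua of a regularized semilinear problem.
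\end{abstract}

\maketitle

\section{Introduction and statements of main results}

Let $N\ge3$. We consider the one-phase Bernoulli problem in the whole space,
$$
\begin{cases}
\Delta u=0 & \text{in } \Omega=\{u>0\},\\
|\nabla u|=1 & \text{on } \partial\Omega,
\end{cases}\leqno{(P)}
$$
where
\begin{itemize}
\item $u:\R^N\to[0,\infty)$ is continuous, with zero set $Z=\{u=0\}$,
\item points are written $x=(y,t)\in\R^n\times\R$, with $n=N-1$ and $r=|y|$.
\end{itemize}
A solution is \emph{classical} if $\Omega$ is a smooth open set and $u$ is smooth up to $\partial\Omega$. Following Hauswirth, H\'elein and Pacard \cite{HHP}, who raised the problem of classifying such sets, $\Omega$ is then called an \emph{exceptional domain}. In electrostatic terms, $Z$ is a conductor whose equilibrium charge is uniformly distributed. We refer to \cite{FR} for a survey of the Bernoulli problem.

Three explicit solutions will play a role. The first two vanish on the unit cylinder and on the unit ball:
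$$
u_c(x)=\int_1^{\max\{r,1\}}s^{1-n}\,ds,\qquad u_b(x)=\int_1^{\max\{|x|,1\}}s^{1-N}\,ds .
$$
The third is the \emph{Alt--Caffarelli cone} $U$ \cite{AC,CJK}. There is exactly one $\gamma>0$ for which the band $\{|t|<\gamma r\}\cap S^{N-1}$ has first Dirichlet eigenvalue $N-1$. The function $U$ is the one-homogeneous extension of the positive eigenfunction, set equal to zero outside $\{|t|<\gamma r\}$ and normalized to solve $(P)$ away from the origin. Many other homogeneous solutions are now known, see for instance \cite{FTZ}.

In the plane the theory is well developed. Exceptional domains of finite connectivity were classified in \cite{KLT,Tr}. Traizet \cite{Tr}, using a correspondence with minimal surfaces, also treated periodic domains. The periodic examples are the hollow vortex rows of Baker, Saffman and Sheffield \cite{BSS}, whose zero sets consist of infinitely many congruent ovals.

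These methods rely on complex analysis, and much less is known for $N\ge3$. A bounded $Z$ must be a ball, by Reichel \cite{Re} and Sirakov \cite{Si}. Liu, Wang and Wei \cite{LWW} constructed solutions of catenoid type. The work closest to ours is that of Fall, Minlend and Weth \cite{FMW} for $N=3$, and of Minlend, Weth and Wu \cite{MWW} for $N\ge4$. By local bifurcation they obtained solutions whose zero set is a small periodic perturbation of a cylinder. Two questions are left open by these results. What happens to such solutions far from the cylinder? Is there an analogue of the planar rows with \emph{compact} bodies in higher dimensions? For surfaces of constant mean curvature the answer to the first question is Delaunay's family, which ends at tangent spheres. The same picture was recently established for Serrin's problem in the plane \cite{CFM,HM}, and the corresponding question for nonlocal mean curvature is posed in \cite{CFW}.

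Our first aim is to answer both questions for $(P)$ in all dimensions. The family does not end at tangent balls. It passes through solutions with conical points, changes topology, and continues to a single ball.

Let $0<L<\infty$. We consider Lipschitz functions $u=u(r,t)$, even and $2L$-periodic in $t$, such that
\begin{equation}\label{shape}
Z\cap\{|t|\le L\}=\{|t|\le\tau,\ r\le\rho(t)\}.
\end{equation}
Here $0<\tau\le L$, and $\rho$ is continuous, even, strictly decreasing on $[0,\tau]$, with $\rho(0)=1$. The last condition only fixes the scale. We say that $(L,u)$ is
\begin{itemize}
\item a \emph{string} if $\tau=L$, $\rho(L)>0$, and $u$ is a classical solution;
\item a \emph{row} if $\tau<L$, $\rho(\tau)=0$, and $u$ is a classical solution;
\item a \emph{conical chain} if $\tau=L$, $\rho(L)=0$, $u$ is a classical solution away from the points $p_k=(0,(2k+1)L)$, $k\in\mathbb Z$, and $s^{-1}u(p_k+s\,\cdot)\to U$ as $s\to0^+$.
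\end{itemize}
The three types are distinguished by the number
$$\sigma(L,u)=\rho(\tau)+\frac{\tau}{L}-1 .$$
For a string, $\sigma\in(0,1)$ is the ratio of the smallest to the largest radius. For a conical chain, $\sigma=0$. For a row, $-\sigma\in(0,1)$ is the proportion of the axis that lies between the bodies. The same formula gives $\sigma(L,u_c)=1$ and $\sigma(\infty,u_b)=-1$.

Finally, with $K_\nu$ the modified Bessel function, set
\begin{equation}\label{mu}
\mu(k)=\min_{g(1)=1}\int_1^\infty\big(g'^2+k^2g^2\big)r^{n-1}\,dr=\frac{kK_{n/2}(k)}{K_{n/2-1}(k)},\qquad k>0 .
\end{equation}
This function is continuous and strictly increasing from $n-2$ to $\infty$. We define $L_*$ by $\mu(\pi/L_*)=n-1$. For example, $L_*=\pi$ when $N=4$.

\begin{thm}\label{t1}
Let $N\ge3$. There is a compact connected set $\cC\subset(0,\infty]\times C(\R^N)$ which contains $(L_*,u_c)$ and $(\infty,u_b)$ and has the following properties.
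\begin{enumerate}
\item Every other element of $\cC$ has $L<\infty$ and is a string, a conical chain or a row.
\item The function $\sigma$ is continuous on $\cC$, and so takes every value in $[-1,1]$.
\item Every $L>L_*$ occurs in $\cC$, and the elements with large finite $L$ are rows.
\item Some conical chain in $\cC$ is a limit of strings, and some conical chain in $\cC$ is a limit of rows.
\end{enumerate}
\end{thm}

\begin{rem}
The elements of $\cC$ near $(L_*,u_c)$ are strings with $\rho$ close to $1$ in $C^2$ (see the proof of Proposition \ref{p:bif}). They are thus perturbations of the kind studied in \cite{FMW,MWW}. We do not use the results of those papers.
\end{rem}

\begin{cor}
Let $N\ge3$ and $0<\theta<1$. Then $\R^N$ contains
\begin{enumerate}
\item an exceptional domain $\{r>\rho(t)\}$ with $\rho$ periodic and $\min\rho=\theta\max\rho$;
\item an exceptional domain whose complement is a periodic row of disjoint smooth compact bodies of revolution, which cover the proportion $\theta$ of the axis.
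\end{enumerate}
\end{cor}

Our second aim concerns the cone itself. A cone that minimizes the Alt--Caffarelli energy is known to be the blow-down of non-homogeneous entire minimizers \cite{DJS,ESV}. This applies to $U$ when $N=7$ \cite{DJ}, but $U$ is not a minimizer for $3\le N\le6$ \cite{CJK}. The change of topology along $\cC$ smooths $U$ in two ways, with no use of minimality.

\begin{thm}\label{t2}
For every $N\ge3$ there are classical solutions $v_1,v_2$ of $(P)$, axially symmetric and even in $t$, such that $R^{-1}v_i(R\,\cdot)\to U$ as $R\to\infty$, and
\begin{enumerate}
\item $Z(v_1)=\{r\le\rho_1(t)\}$, where $\rho_1(0)=1$ and $\rho_1$ increases for $t>0$;
\item $Z(v_2)=\{|t|\ge1,\ r\le\rho_2(t)\}$, where $\rho_2(1)=0$ and $\rho_2$ increases for $t>1$.
\end{enumerate}
\end{thm}

To our knowledge, Theorem \ref{t1} is new for all $N\ge3$, and Theorem \ref{t2} is new for $3\le N\le6$.

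The method is taken from Ramos Quoirin and Umezu \cite{RQU}, who studied a concave-convex equation whose nonlinearity is not differentiable at $u=0$. They replace the singular term by one that is linear at zero, and perturb the weight to remove a degeneracy. They then construct global continua for the regularized problem, bound them from above and below, and apply Whyburn's theorem on limits of connected sets. We regard the free boundary condition as a singular reaction term at $u=0$ and proceed in the same way, with the equation
\begin{equation}\label{reg0}
\Delta u=\beta_\ep(u)+\ep\, m(t/L)\,u .
\end{equation}
Here $\beta_\ep$ concentrates at zero and $m$ is a periodic weight. The advantage is that solutions of \eqref{reg0} stay smooth when the neck closes. The weight makes them strictly monotone in $t$, which prevents the limit continuum from following the cylinder for all $L$. As \eqref{reg0} has no suitable line of trivial solutions, we use Browder's continuation theorem where \cite{RQU} uses global bifurcation.

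Several other ingredients are borrowed. The term $\beta_\ep$, its gradient estimate and the one-dimensional barriers come from \cite{BCN,CS,LW}. Regularization followed by a limit of continua was used for vortex rings by Amick and Turner \cite{AT}. The test function in \eqref{stab} below is that of \cite{FRRO}. A similar passage through a double cone was predicted by Kol \cite{Kol} for black strings and black holes.

Section 2 describes the free boundary of a class of monotone weak solutions. Section 3 shows what such solutions can be for short and long periods. The regularized problem is treated in Section 4, and Theorems \ref{t1} and \ref{t2} are proved in Section 5.

\subsection{Notation}
\begin{itemize}
\item Convergence of functions is locally uniform unless stated otherwise, and $C(\R^N)$ carries a metric for this convergence.
\item We write $\Omega(u)$ and $Z(u)$ when the function has to be specified. The interior of $Z$ is $Z^\circ$.
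\item The \emph{axis} is $\{r=0\}$, and $e=(0,1)$ is its direction. Since $n\ge2$, the axis is removable for bounded harmonic functions and $\{r>0\}$ is connected.
\item If $u(0,t)=0$ then $\rho(t)=\sup\{r: u(r,t)=0\}$.
\item At smooth points of $\partial\Omega$, $\nu$ is the unit normal pointing into $\Omega$.
\end{itemize}

\section{The free boundary of monotone solutions}

Let $C_0\ge1$ and $c_0>0$ be the constants of Lemmas \ref{l:lip} and \ref{l:nd}, which depend only on $N$. We call $u$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[$(A_1)$] $u=u(r,t)\ge0$ is non-decreasing in $r$, $C_0$-Lipschitz, and harmonic in $\Omega$.
\item[$(A_2)$] There are no $\varphi\in C^2$ and $x_0\in\R^N$ such that either
\begin{itemize}
\item[(i)] $u-\varphi$ has a local minimum at $x_0$, $\Delta\varphi(x_0)>0$ and $|\nabla\varphi(x_0)|>1$, or
\item[(ii)] $x_0\in\overline\Omega$, $(u-\varphi)|_{\overline\Omega}$ has a local maximum at $x_0$, $\Delta\varphi(x_0)<0$ and $|\nabla\varphi(x_0)|<1$.
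\end{itemize}
\item[$(A_3)$] $\sup_{B_s(x_0)}u\ge c_0s$ whenever $x_0=(y_0,t_0)\in\partial\Omega$ and $0<s\le|y_0|$.
\item[$(A_4)$] For every $t$ there is $r$ with $u(r,t)>0$.
\end{itemize}
The class is invariant under translations in $t$ and under $u\mapsto s^{-1}u(s\,\cdot)$. Admissible functions are subharmonic. In $(A_2)$ the extremum may be assumed strict, after changing $\varphi$ by $\mp|x-x_0|^4$.

Condition $(A_2)$ implies the viscosity formulation of \cite{DS}. That is, if $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$ and $\varphi^+$ touches $u$ from below (above) at $x_0\in\partial\Omega$, then $|\nabla\varphi(x_0)|\le1$ ($\ge1$). To see this, apply $(A_2)$ to $(1\mp\eta)\varphi\pm M\varphi^2$ with $\eta$ small and $M$ large. In particular, $|\nabla u|=1$ wherever $\partial\Omega$ is smooth.

We use three known results.
\begin{itemize}
\item[$(F_1)$] \cite[Theorems 1.1 and 1.2]{DS}, \cite{KN}. Let $u$ be a viscosity solution of $(P)$ with $0\in\partial\Omega$. If $\partial\Omega$ is a Lipschitz graph near $0$, then $u$ is classical near $0$. There is $\bar\eta(N)>0$ such that if
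$$(x\cdot\xi-\bar\eta)^+\le u\le(x\cdot\xi+\bar\eta)^+\quad\text{in }B_1$$
for a unit vector $\xi$, then $u$ is classical in $B_{1/2}$, with universal $C^k$ bounds for $\partial\Omega$ in $B_{1/4}$.
\item[$(F_2)$] \cite[Lemma 11.17]{CS}. Let $u\ge0$ be Lipschitz and harmonic in $\Omega$. Let $x_0\in\partial\Omega$ lie on the boundary of a ball $B$ with $B\subset\Omega$ or $B\subset Z$. Let $\xi$ be the unit normal to $\partial B$ at $x_0$, inward in the first case and outward in the second. Then $s^{-1}u(x_0+sx)\to\alpha\,x\cdot\xi$ on $\{x\cdot\xi\ge0\}$ as $s\to0^+$, for some $\alpha\ge0$. In the first case $\alpha>0$.
\item[$(F_3)$] \cite{We}. Set
$$W(u,s)=s^{-N}\int_{B_s}\big(|\nabla u|^2+1_{\Omega}\big)-s^{-N-1}\int_{\partial B_s}u^2 .$$
If $u$ is Lipschitz and is a classical solution in $B_R\setminus\{0\}$, then for $0<s_1<s_2<R$
$$W(u,s_2)-W(u,s_1)=2\int_{B_{s_2}\setminus B_{s_1}}\frac{(x\cdot\nabla u-u)^2}{|x|^{N+2}}.$$
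\end{itemize}
The identities behind $(F_3)$ are unaffected by the point $0$, because $\nabla u$ is bounded. Note that $W(U,s)=\Theta:=|\Omega(U)\cap B_1|<|B_1|$.

Two elementary facts about limits will also be needed. First, let $u_j$ be subharmonic and locally uniformly Lipschitz, with $u_j\to u$. Then
\begin{equation}\label{strong}
\nabla u_j\to\nabla u\quad\text{in }L^2_{loc},
\end{equation}
as one sees by testing the locally bounded measures $\Delta(u_j-u)$ with $\zeta(u_j-u)$, $\zeta$ a cut-off. Second, suppose that $u_j\to u$ and that
\begin{equation}\label{supp}
\text{each compact subset of $Z^\circ(u)$ lies in $Z(u_j)$ for $j$ large.}
\end{equation}
Then strict extrema in $(A_2)$ for $u$ are limits of extrema for $u_j$. Hence $(A_2)$ passes from $u_j$ to $u$.

\begin{lem}\label{l:lim}
Let $u_j$ be admissible and $u_j\to u$. If $u$ satisfies $(A_4)$, then \eqref{supp} holds and $u$ is admissible.
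\end{lem}

\begin{proof}
Property $(A_1)$ is clear. Let $B$ be a ball with $\overline B\subset Z^\circ(u)\cap\{r>0\}$. By $(A_3)$, $B$ does not meet $\partial\Omega(u_j)$ for $j$ large, so $u_j=0$ or $u_j>0$ throughout $B$. Suppose the second case occurs for infinitely many $j$. These $u_j$ are positive, hence harmonic, in the domain swept out from $B$ by increasing $r$. Then $u$ is harmonic there and vanishes in $B$, so it vanishes there, contrary to $(A_4)$. This proves \eqref{supp} off the axis. Monotonicity in $r$ extends it to the axis, and $(A_2)$ follows.

Every $x_0\in\partial\Omega(u)$ is a limit of points of $\partial\Omega(u_j)$. Otherwise $u$ would be harmonic near $x_0$, and so zero near $x_0$. This gives $(A_3)$.
\end{proof}

Let $I$ be one of the intervals $[0,L]$, $[0,\infty)$, $(-\infty,0]$, with endpoints $t_-<t_+$. We call $u$ \emph{monotone on $I$} if it is non-decreasing in $t\in I$ and symmetric about the plane $t=t_\pm$ whenever $t_\pm$ is finite.

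\begin{prop}\label{p:reg}
Let $u$ be admissible and monotone on $I$, with $Z\neq\emptyset$. If $t_-$ is finite, assume $\rho(t_-)>0$. Set $\tau=\sup\{t\in I:u(0,t)=0\}$. Then:
\begin{enumerate}
\item $u$ is a classical solution near every point with $t\in I$, except possibly the point $(0,t_+)$ when $\tau=t_+<\infty$ and $\rho(t_+)=0$.
\item $\tau>t_-$, and $\rho$ is continuous on $I\cap\{t\le\tau\}$. It is positive and smooth for $t<\tau$, and $\rho(\tau)=0$ if $\tau<t_+$.
\item Either $u$ is independent of $t$, or $\rho'<0$ on $(t_-,\tau)$ and $u_t>0$ in $\Omega\cap\{t_-<t<t_+\}$ up to the smooth part of $\partial\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\rho(t_1)=0$ for some $t_1<\tau$, then for $t_1<t<\tau$ the zero set is a segment of the axis. By removability $u$ is harmonic across this segment, which violates the strong maximum principle. Hence $\rho>0$ for $t<\tau$.

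Near a point of $\partial\Omega$ with $r>0$ and $t_-<t<t_+$, the function $u$ is non-decreasing in both $r$ and $t$. So $\partial\Omega$ is a Lipschitz graph there, and $(F_1)$ applies. We next treat three special points $x_0=(y_0,t_0)$, each with a direction $\xi$:
\begin{itemize}
\item[(a)] $t_0=t_-$ is finite, $|y_0|=\rho(t_-)$, and $\xi=(y_0/|y_0|,0)$;
\item[(b)] $t_0=t_+=\tau$ is finite, $|y_0|=\rho(t_+)>0$, and $\xi=(y_0/|y_0|,0)$;
\item[(c)] $y_0=0$, $t_-<t_0=\tau<t_+$, and $\xi=e$.
\end{itemize}
In case (a) we have $\{r>|y_0|\}\subset\Omega$. In case (b) we have $\{r\le|y_0|\}\subset Z$. In case (c), $\Omega$ contains a slab adjacent to the plane $t=\tau$. So $(F_2)$ applies in each case.

Put $u_s(x)=s^{-1}u(x_0+sx)$. Near $x_0$ the function $u$ is non-decreasing in the direction $\xi$. Together with $(F_2)$ this gives
$$u_s\to\alpha\,(x\cdot\xi)^+\quad\text{in }\R^N .$$
Here $\alpha>0$, by $(F_2)$ in cases (a) and (c), and by $(A_3)$ in case (b).

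Let $B$ be a closed ball in $\{x\cdot\xi<0\}$, disjoint from the axis in case (c). By $(A_3)$, for small $s$ either $u_s=0$ or $u_s>0$ throughout $B$. If the latter held along a sequence, $u_s$ would be harmonic on the translates of $B$ in the direction $\xi$. The limit would then be harmonic across $\{x\cdot\xi=0\}$, which is false. Using monotonicity in $r$ in case (c), we obtain \eqref{supp}. The limit therefore satisfies $(A_2)$, so $\alpha=1$. It follows that $u_s$ satisfies the flatness condition of $(F_1)$ for small $s$. Thus $u$ is classical near $x_0$, with $\nu(x_0)=\xi$.

In case (a) this shows that $\tau>t_-$ and that the points $(r,t_-)$ with $r<\rho(t_-)$ belong to $Z^\circ$. Points of the axis with $t\in I$, $t<\tau$ also belong to $Z^\circ$. All of $\partial\Omega$ has now been accounted for, apart from the exception in (1).

On the smooth part of $\partial\Omega$ we have $\nabla u=\nu$. Differentiating $|\nabla u|^2=1$ tangentially and using $\Delta u=0$, we find for each constant vector $\xi$ that
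\begin{equation}\label{robin}
\partial_\nu(\partial_\xi u)=-\kappa\,\partial_\xi u,\qquad \kappa=\operatorname{div}_{\partial\Omega}\nu .
\end{equation}
The harmonic function $\partial_{y_1}u$ is non-negative and non-zero in the connected set $\Omega\cap\{y_1>0\}$. By \eqref{robin} and Hopf's lemma it cannot vanish on $\partial\Omega\cap\{y_1>0\}$. Hence $u_r>0$ on $\partial\Omega\cap\{r>0\}$. This excludes radial segments in $\partial\Omega$, and (2) follows from the implicit function theorem and the closedness of $Z$. The same argument applied to $u_t$ gives (3).
\end{proof}

\begin{lem}\label{l:hom}
Let $v_j$ be admissible with $v_j(2,0)>0$ and $v_j\to v$. Assume that $v$ is even in $t$ and non-increasing in $|t|$.
\begin{enumerate}
\item If $v\equiv0$, then each compact subset of $\{r>0\}$ lies in $\Omega(v_j)$ for $j$ large, and $W(v_j,1)\to|B_1|$.
\item If $v\not\equiv0$, then $v$ is admissible. If moreover $v$ is one-homogeneous, then $v=U$.
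\end{enumerate}
\end{lem}

\begin{proof}
(1) By $(A_3)$, $\partial\Omega(v_j)$ leaves every compact subset of the connected set $\{r>0\}$. Since $v_j(2,0)>0$, the first claim follows. The second follows from the first and \eqref{strong}.

(2) Suppose $v(\cdot,t_1)\equiv0$. Then $v=0$ for $|t|\ge|t_1|$. In the slab $|t|<|t_1|$ the function $v$ is subharmonic, of at most linear growth, and zero on the boundary. By the Phragm\'en--Lindel\"of principle $v\equiv0$, a contradiction. So $(A_4)$ holds and Lemma \ref{l:lim} applies.

If $v$ is homogeneous, monotonicity gives $\Omega(v)=\{|t|<\gamma'r\}$ for some $\gamma'\in(0,\infty]$. Removability of the axis excludes $\gamma'=\infty$. Thus $v|_{S^{N-1}}$ is a positive Dirichlet eigenfunction of a band, with eigenvalue $N-1$. Hence $\gamma'=\gamma$ and $v$ is a multiple of $U$. By $(A_2)$, $v=U$.
\end{proof}

\begin{prop}\label{p:cone}
In the exceptional case of Proposition \ref{p:reg}(1), set $\tilde u=u(\cdot+t_+e)$. Then $s^{-1}\tilde u(s\,\cdot)\to U$ and $W(\tilde u,s)\to\Theta$ as $s\to0^+$.
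\end{prop}

\begin{proof}
Since $\tilde u(0)=0$, the monotone function $W(\tilde u,\cdot)$ is bounded near $0$. By $(F_3)$, every limit of $s^{-1}\tilde u(s\,\cdot)$ as $s\to0^+$ is one-homogeneous. By Lemma \ref{l:hom} it equals $0$ or $U$. The set of all such limits is connected, so it is $\{0\}$ or $\{U\}$.

Suppose it is $\{0\}$. By Lemma \ref{l:hom}(1), the functions $w_s=\tilde u(s\,\cdot)/\tilde u(s,0)$ are positive and harmonic on any given compact subset of $\{r>0\}$ for small $s$. By Harnack's inequality they subconverge to a positive harmonic function in $\{r>0\}$. This function is non-decreasing in $r$, so it is locally bounded and extends to $\R^N$. It is therefore identically $1$. Hence $\tilde u(s/2,0)/\tilde u(s,0)\to1$ as $s\to0^+$. This is incompatible with $0<\tilde u(s,0)\le C_0s$.

The limit is thus $U$. The convergence of $W$ follows from \eqref{strong} and \eqref{supp}.
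\end{proof}

\section{Rigidity results for short and long periods}

Let $\cS$ be the set of pairs $(L,u)$, $0<L\le\infty$, with the following properties. The function $u$ is admissible and monotone on $[0,L]$, read as $[0,\infty)$ if $L=\infty$. It satisfies $u(1,0)=0$ and $u>0$ for $r>1$. Finally,
\begin{equation}\label{stab}
(n-1)\int\frac{u_r^2}{r^2}\,\eta^2\le\int u_r^2\,|\nabla\eta|^2\qquad\text{for all }\eta\in C_c^1(\{r>0,\ 0<t<L\}).
\end{equation}
If $(L,u)\in\cS$ and $u$ is independent of $t$, then $u=u_c$ by $(A_1)$ and $(A_2)$. By Propositions \ref{p:reg} and \ref{p:cone}, every other element of $\cS$ with $L<\infty$ is a string, a conical chain or a row.

\begin{lem}\label{l:comp}
Every sequence $(L_j,u_j)$ in $\cS$ has a subsequence which converges to some $(L,u)$ with $0\le L\le\infty$, and \eqref{supp} holds along it. If $L>0$ then $(L,u)\in\cS$. If $L=0$ then $u=u_c$.
\end{lem}

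\begin{proof}
A convergent subsequence exists by $(A_1)$ and $u_j(0)=0$. Applying $(A_3)$ at the point $(r,t)=(1,0)$, we get $u\not\equiv0$. In $\{r>1\}$ the limit $u$ is harmonic and, by monotonicity in $r$, not identically zero. So it is positive there, and Lemma \ref{l:lim} applies. Inequality \eqref{stab} passes to the limit by \eqref{strong}. If $L=0$, then $u$ is independent of $t$.
\end{proof}

\begin{prop}\label{p:inf}
If $(\infty,u)\in\cS$, then $u=u_b$.
\end{prop}

\begin{proof}
Suppose first that $u$ vanishes on the whole axis. Then $u\le C_0r$, and $u(\cdot+Te)$ converges as $T\to\infty$ to a Lipschitz function $w(r)$. We have $w(0)=0$ and $w>0$ for $r>1$, and $w$ is harmonic where it is positive. So there are $a\ge0$ and $c>0$ such that $w'=0$ for $r<a$ and $w'=cr^{1-n}$ for $r>a$. As $w$ is Lipschitz, $a>0$.

By \eqref{strong}, $w$ satisfies \eqref{stab} for all $\eta\in C^1_c(\{r>0\})$. Taking $\eta=\eta_1(r)\eta_2(t/T)$ and letting $T\to\infty$, we obtain
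$$(n-1)\int_a^\infty r^{-1-n}\eta_1^2\,dr\le\int_a^\infty r^{1-n}\eta_1'^2\,dr .$$
This fails for large $R$ if $\eta_1=1$ on $[a,R]$, $\eta_1=0$ on $[2R,\infty)$ and $|\eta_1'|\le2/R$ on $[R,2R]$.

Therefore $\tau<\infty$. By Proposition \ref{p:reg}, $Z$ is the closure of a smooth bounded domain with connected complement. Being positive and harmonic outside $Z$, the function $u$ has a finite limit $M>0$ at infinity. Then $1-u/M$ is the capacitary potential of $Z$, and its normal derivative is constant on $\partial Z$. By Reichel's theorem \cite{Re}, a domain with this property is a ball. The symmetries and $\rho(0)=1$ give $u=u_b$.
\end{proof}

\begin{prop}\label{p:bif}
Let $(L_j,u_j)\in\cS$, with $L_j$ bounded, $u_j\ne u_c$ and $u_j\to u_c$. Then $L_j\to L_*$.
\end{prop}

\begin{proof}
By \eqref{supp} and periodicity, $u_j$ is a string for large $j$ and $\rho_j\to1$ uniformly. Moreover, the flatness condition of $(F_1)$ holds at a fixed small scale around every point of $\partial\Omega(u_j)$. The resulting bounds give $\rho_j\to1$ in $C^2(\R)$. In particular, the curvature $\kappa_j$ in \eqref{robin} tends to $n-1$ uniformly.

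Let $D_j=\Omega(u_j)\cap\{0<t<L_j\}$ and $\Gamma_j=\partial\Omega(u_j)\cap\{0<t<L_j\}$. The function $\psi=\partial_tu_j$ is bounded and harmonic in $D_j$, positive in $D_j\cup\Gamma_j$, and zero on the planes $t=0$ and $t=L_j$. By separation of variables, $\psi$ and $\nabla\psi$ decay exponentially as $r\to\infty$. By \eqref{robin}, every smooth $\phi$ with compact support in $D_j\cup\Gamma_j$ satisfies
$$\int_{D_j}|\nabla\phi|^2-\int_{\Gamma_j}\kappa_j\phi^2=\int_{D_j}\psi^2\,|\nabla(\phi/\psi)|^2\ge0 .$$
The left side vanishes for $\phi=\psi$. Hence
\begin{equation}\label{ray}
\inf_\phi\frac{\int_{D_j}|\nabla\phi|^2}{\int_{\Gamma_j}\kappa_j\phi^2}=1,
\end{equation}
where $\phi$ ranges over the axially symmetric functions in $H^1(D_j)$ which vanish on the two planes.

The map $(r,t)\mapsto(r+1-\rho_j(t),t)$ sends $D_j$ onto $\{r>1,\ 0<t<L_j\}$. It changes the integrals in \eqref{ray} by factors $1+o(1)$, uniformly in $\phi$. Expanding $\phi$ in a sine series and recalling \eqref{mu}, we see that the infimum is $(1+o(1))\mu(\pi/L_j)/(n-1)$. Thus $\mu(\pi/L_j)\to n-1$, that is, $L_j\to L_*$.
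\end{proof}

\begin{cor}\label{c:ends}
There are $0<L_0<L_1<\infty$ such that every $(L,u)\in\cS$ with $L\le L_0$ has $u=u_c$, and every $(L,u)\in\cS$ with $L_1\le L<\infty$ is a row with $\tau<2$.
\end{cor}

\begin{proof}
If $L_j\to0$, then $u_j\to u_c$ by Lemma \ref{l:comp}, and Proposition \ref{p:bif} forces $u_j=u_c$ for large $j$. If $L_j\to\infty$, then $u_j\to u_b$ by Proposition \ref{p:inf}, so $u_j(0,2)>0$ for large $j$.
\end{proof}

\section{Continuation for a regularized problem}

Set
$$V(s)=10\,\big((1-s)^+\big)^3,\qquad \beta(s)=sV(s),\qquad G(s)=2\int_0^s\beta ,$$
so that $V$ is non-increasing and $G(s)=1$ for $s\ge1$. Let $\beta_\ep(s)=\ep^{-1}\beta(s/\ep)$ and $m(s)=(1+\cos\pi s)/2$. For $0<\ep\le1/9$ and $0<L<\infty$ we consider
$$
\begin{cases}
\Delta u=\beta_\ep(u)+\ep\,m(t/L)\,u & \text{in } \Sigma=\{r<1/\ep\},\\
u=\text{const} & \text{on }\partial\Sigma,\\
u(1,0)=\ep/2 .
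\end{cases}\leqno{(P_{L,\ep})}
$$
The boundary constant is unknown. By a solution we mean a positive function $u(r,t)$ which is even and $2L$-periodic in $t$, non-decreasing in $r$, and has $u_t>0$ in $\Sigma\cap\{0<t<L\}$. Solutions are of class $C^3$ in $\Sigma$. We extend them to $\R^N$ by their boundary value.

\begin{prop}\label{p:cont}
Let $0<L'<L''<\infty$. There is a compact connected set of pairs $(L,u)\in[L',L'']\times C(\R^N)$, with $u$ a solution of $(P_{L,\ep})$, which meets both $\{L=L'\}$ and $\{L=L''\}$.
\end{prop}

\begin{proof}
We use the variable $s=t/L$. Let $X$ be the Banach space of $C^1$ functions $v(r,s)$ on $\overline\Sigma$ which are even and $2$-periodic in $s$. Let $K\subset X$ be the closed convex set of those $v\ge0$ which are non-decreasing in $r$ and in $s\in[0,1]$. For $(L,v)\in[L',L'']\times K$ put
$$q=\ep^{-2}V(v/\ep)+\ep\,m(s),\qquad \Delta_L=\Delta_y+L^{-2}\partial_s^2 .$$
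Let $z\in X$ be the solution of $\Delta_Lz=qz$ with $z=1$ on $\partial\Sigma$. Since $0\le q\le11\ep^{-2}$, comparison with radial solutions gives $c_\ep\le z\le1$, where $c_\ep>0$ is independent of $(L,v)$.

The coefficient $q$ is non-increasing in $r$, and $q_s<0$ for $0<s<1$. The derivative $w=\partial_{y_1}z$ is a weak solution of
$$-\Delta_Lw+qw=-z\,\partial_{y_1}q\ge0\quad\text{in }\Sigma\cap\{y_1>0\},$$
and it is non-negative on the boundary of this set because $z\le1$. Hence $z_r\ge0$. Likewise, $w=z_s$ satisfies $-\Delta_Lw+qw=-zq_s>0$ in $\Sigma\cap\{0<s<1\}$ and vanishes on the boundary. So $z_s>0$ there.

Thus $T(L,v)=\ep z/(2z(1,0))$ defines a continuous map $[L',L'']\times K\to K$. Its range is bounded in $W^{2,p}$ over one period for every $p<\infty$, so it is relatively compact in $X$. Browder's theorem \cite{Br} states that, for such a map, the set $\{(L,v):T(L,v)=v\}$ contains a compact connected subset meeting $\{L=L'\}$ and $\{L=L''\}$. For each of its elements, $u(r,t)=v(r,t/L)$ solves $(P_{L,\ep})$.
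\end{proof}

We now bound the solutions from above and from below, independently of $L$ and $\ep$.

\begin{lem}\label{l:lip}
There is $C_0=C_0(N)\ge1$ such that every solution of $(P_{L,\ep})$ satisfies $|\nabla u(x)|\le C_0$ for $|x|\le\ep^{-1/2}$.
\end{lem}

\begin{proof}
Suppose first that $u(x)\le\ep$ and $|x|\le2\ep^{-1/2}$. The function $w=\ep^{-1}u(x+\ep\,\cdot)$ is positive in $B_1$, with $|\Delta w|\le11w$ and $w(0)\le1$. Harnack's inequality and the interior gradient estimate give $|\nabla u(x)|\le C$.

Now let $u(x)>\ep$ and $|x|\le\ep^{-1/2}$, and let $d$ be the distance from $x$ to $\{u\le\ep\}$. Since $u(0)\le\ep/2$, we have $d\le|x|$. The function $w=d^{-1}(u(x+d\,\cdot)-\ep)$ is positive in $B_1$ and solves $\Delta w=cw+g$ with $0\le c,g\le1$. It vanishes at some $\xi\in\partial B_1$, where $|\nabla w(\xi)|\le C$ by the first case.

Let $\omega\ge0$ solve $-\Delta\omega+c\omega=g$ in $B_1$ with $\omega=0$ on $\partial B_1$, so that $\|\omega\|_{C^1}\le C$. Then $w_1=w+\omega$ is a positive solution of $\Delta w_1=cw_1$ with $w_1(\xi)=0$. Harnack's inequality and Hopf's barrier give $w_1(0)\le C|\nabla w_1(\xi)|\le C$. Consequently $|\nabla w_1(0)|\le C$, and so $|\nabla u(x)|\le C$.
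\end{proof}

In the rest of this section, $u_k$ solves $(P_{L_k,\ep_k})$, where $\ep_k\to0$, $L_k\to L\in(0,\infty)$ and $u_k\to u$. We often write $\ep$ for $\ep_k$.

\begin{lem}\label{l:nd}
There is $c_0=c_0(N)>0$ with the following property. If $u_k(x_k)=\ep_k/2$ and $x_k\to x_0=(y_0,t_0)$, then $\sup_{B_s(x_0)}u\ge c_0s$ for $0<s\le|y_0|$. The same holds if the hypothesis is satisfied along a subsequence.
\end{lem}

\begin{proof}
In the $(r,t)$ half-plane, let $D_\varrho$ be the disc of radius $\varrho$ centred at the point representing $x_k$. Let $\ep<\varrho<s/4$. By monotonicity in $r$, the circle $\partial D_\varrho$ contains a point where $u_k\le\ep/2$ and a point where $u_k\ge\ep/2$. So it contains a point where $u_k=\ep/2$. By Lemma \ref{l:lip}, we have $\ep/4\le u_k\le3\ep/4$ on an arc of length $\ep/(4C_0)$, and there $\beta_\ep(u_k)\ge c/\ep$. Integration in $\varrho$ gives, for large $k$,
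$$\iint_{D_{s/4}}\beta_\ep(u_k)\,dr\,dt\ge cs .$$
Take a cut-off $\zeta(r,t)\ge0$ equal to $1$ on $D_{s/4}$ and supported in $D_{s/2}$. On its support $r$ is comparable with $|y_0|\ge s$, so we may assume $|\Delta\zeta|\le Cs^{-2}$. Then
$$cs|y_0|^{n-1}\le\int_{\R^N}\zeta\,\Delta u_k=\int_{\R^N}u_k\,\Delta\zeta\le C|y_0|^{n-1}\sup_{D_{s/2}}u_k ,$$
and we let $k\to\infty$.
\end{proof}

\begin{prop}\label{p:limit}
The limit $(L,u)$ belongs to $\cS$.
\end{prop}

\begin{proof}
Clearly $u$ satisfies $(A_1)$, is monotone on $[0,L]$, and has $u(1,0)=0$. Lemma \ref{l:nd}, applied at $(r,t)=(1,0)$, shows that $u\not\equiv0$.

\emph{Step 1: $u_k/\ep_k\to0$ locally uniformly in $Z^\circ$.} By Lemma \ref{l:nd}, the level sets $\{u_k=\ep_k/2\}$ leave every compact subset of $Z^\circ\cap\{r>0\}$. By monotonicity, each point of this open set can be joined within it to a point with $0<r<1$ and $t\in2L\mathbb Z$. Near the latter point there are points where $u_k\le\ep_k/2$. Hence $u_k<\ep_k/2$ on compact subsets of $Z^\circ\cap\{r>0\}$ for large $k$. By monotonicity in $r$ the same holds on compact subsets of $Z^\circ$.

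In a ball $B_\delta(x)$ with closure in $Z^\circ$, the function $w=u_k/\ep$ thus satisfies $w\le1/2$ and $\Delta w\ge\ep^{-2}V(1/2)\,w$. Comparison with
$$\frac{|\cdot-x|^2}{2\delta^2}+\frac{N\ep^2}{V(1/2)\,\delta^2}$$
gives $w(x)\le C\ep^2\delta^{-2}$.

\emph{Step 2: $u>0$ for $r>1$.} Since $u_k\ge\ep_k/2$ for $r\ge1$, Step 1 shows that $Z^\circ\subset\{r<1\}$. By monotonicity, any zero of $u$ with $r>1$ then lies on one of the planes $t\in2L\mathbb Z$. If $u$ vanished on all of $\{t=0\}$, it would vanish on $\{t=2L\}$ too, and the Phragm\'en--Lindel\"of principle would give $u\equiv0$. So $\rho(0)<\infty$.

Suppose $\rho(0)>1$, and take $x_0=(y_0,0)$ with $|y_0|=\rho(0)$. Let $\xi=(y_0/|y_0|,0)$. By $(F_2)$ and monotonicity in $r$, we have $s^{-1}u(x_0+sx)\to\alpha(x\cdot\xi)^+$ with $\alpha>0$. But $u$ is harmonic near $x_0$ for $t>0$, so the limit is harmonic in $\{t>0\}$. This is a contradiction. Hence $\rho(0)=1$, which also gives $(A_4)$.

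\emph{Step 3: $(A_3)$ holds.} Let $x_0=(y_0,t_0)\in\partial\Omega$ with $y_0\ne0$ and $0\le t_0\le L$. Every ball about $x_0$ contains a point of $\Omega$, where $u_k>\ep_k$ for large $k$. It also contains a point where $u_k\le\ep_k/2$ for large $k$. Indeed, if $t_0=0$ then $|y_0|\le1$ and $x_0$ is such a point. If $t_0>0$, then $x_0$ lies in the closure of $Z^\circ$ by monotonicity, and Step 1 applies. So $x_0$ is a limit of points where $u_k=\ep_k/2$, and Lemma \ref{l:nd} gives the claim.

\emph{Step 4: $(A_2)$ holds.} Suppose that (i) occurs, with a strict minimum. Choose $\delta>0$ with $|\nabla\varphi(x_0)|^2>1+\delta$, and set
$$H(s)=\sqrt{G(s/\ep)+\delta},\qquad z_k=\int_0^{u_k}\frac{ds}{H(s)} .$$
Then $z_k\to u/\sqrt{1+\delta}$. Since $HH'=\beta_\ep$, we have
$$H(u_k)\,\Delta z_k=\beta_\ep(u_k)\big(1-|\nabla z_k|^2\big)+\ep\,m\,u_k .$$
The function $z_k-\varphi/\sqrt{1+\delta}$ has local minima $x_k\to x_0$. At these points $|\nabla z_k|>1$ and $\Delta z_k\ge c>0$. Thus $c\sqrt\delta\le\ep_ku_k(x_k)\to0$, which is impossible.

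Suppose that (ii) occurs, with a strict maximum on $\overline\Omega\cap B$ for a closed ball $B$ centred at $x_0$. Choose $a\in(0,1)$ so small that $|\nabla\varphi(x_0)|<\theta:=\sqrt{1-G(a)}$. Let $\Phi$ solve
$$\Phi''=\beta_\ep(\Phi),\qquad\Phi(0)=a\ep,\qquad\Phi'(0)=0 .$$
Then $\Phi$ is even, $\Phi'>0$ on $(0,\infty)$, and $\Phi(s)=\theta|s|+O(\ep)$. On $S_k=\{u_k\ge a\ep\}\cap B$ write $u_k=\Phi(z_k)$ with $z_k\ge0$, so that $z_k=u_k/\theta+O(\ep)$.

Each point of $\Omega\cap B$ lies in $S_k$ for large $k$. By Step 1, all limit points of the sets $S_k$ lie in $\overline\Omega$. Hence the maximum $M_k$ of $z_k-\varphi/\theta$ on $S_k$ is attained at points $x_k\to x_0$. Put $\psi=\varphi/\theta+M_k$. We have $u_k\le\Phi(\psi)$ on $S_k$, and also on $B\setminus S_k$ because $\Phi\ge a\ep$. Equality holds at $x_k$. At this point, therefore,
$$\beta_\ep(u_k)\le\Delta u_k\le\beta_\ep(u_k)|\nabla\psi|^2+\Phi'(\psi)\,\Delta\psi .$$
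For large $k$ we have $|\nabla\psi|<1$ and $\Delta\psi<0$ at $x_k$. The numbers $\beta_\ep(u_k(x_k))$ and $\Phi'(\psi(x_k))$ are non-negative and not both zero. This is a contradiction.

\emph{Step 5: \eqref{stab} holds.} Let $\mathcal L=-\Delta+\beta_\ep'(u_k)+\ep\,m(t/L_k)$. Differentiating the equation, we get
$$\mathcal L(\partial_tu_k)=-\frac{\ep}{L_k}\,m'(t/L_k)\,u_k,\qquad \mathcal L(\partial_ru_k)=-\frac{n-1}{r^2}\,\partial_ru_k .$$
In $\Sigma\cap\{0<t<L_k\}$ the function $\partial_tu_k$ is a positive supersolution of $\mathcal L$. So the quadratic form of $\mathcal L$ is non-negative on functions with compact support there. Evaluating it at $\eta\,\partial_ru_k$ gives the inequality in \eqref{stab} for $u_k$. We pass to the limit by \eqref{strong}.
\end{proof}

\section{Existence of the continuum: results and expectations}

We use Whyburn's theorem \cite[Chapter I, (9.1)]{Wh} in the following form. Let $E_k$ be connected subsets of a metric space, with $\bigcup_kE_k$ relatively compact. Suppose that some sequence of points $p_k\in E_k$ converges. Then the set $\limsup E_k$ of all subsequential limits of such sequences is compact and connected.

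\begin{proof}[Proof of Theorem \ref{t1}]
Let $L_0,L_1$ be as in Corollary \ref{c:ends}, and fix an integer $j\ge L_1$. For a sequence $\ep_k\to0$, let $E_k$ be the set given by Proposition \ref{p:cont} for the interval $[L_0,j]$. Each $E_k$ is compact, and Lemma \ref{l:lip} shows that their union is relatively compact. After passing to a subsequence we may apply Whyburn's theorem. The set $\cK_j=\limsup_kE_k$ is compact and connected, and it meets $\{L=L_0\}$ and $\{L=j\}$. By Proposition \ref{p:limit}, $\cK_j\subset\cS$. By Corollary \ref{c:ends}, it contains $(L_0,u_c)$ and a row with $L=j$.

Next we collapse the cylinders to one point. For $(L,u)\in\cS$ define
$$
\Pi(L,u)=\begin{cases}(L_*,u_c)&\text{if }u=u_c,\\ (L,u)&\text{otherwise.}\end{cases}
$$
By Propositions \ref{p:inf} and \ref{p:bif}, $\Pi$ is continuous. So each $\Pi(\cK_j)$ is connected and contains $(L_*,u_c)$. Let $\cC$ be the closure of $\bigcup_j\Pi(\cK_j)$. It is connected. The point $(L_*,u_c)$ is not isolated in $\Pi(\cK_j)$, so Lemma \ref{l:comp} and Corollary \ref{c:ends} show that $\cC$ is a compact subset of $\cS$. It contains an element with $L=\infty$, which must be $(\infty,u_b)$. By Proposition \ref{p:bif}, its only element with $u=u_c$ is $(L_*,u_c)$. This proves (1). Assertion (3) follows from connectedness and Corollary \ref{c:ends}.

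To prove (2), let $(L_i,u_i)\to(L,u)$ in $\cC$, and denote by $\tau_i,\rho_i$ the data of $u_i$. If $L=\infty$, then $\sigma(L_i,u_i)\to-1$ by Corollary \ref{c:ends}. Let $L<\infty$. Limits of zeros of $u_i$ are zeros of $u$, so $\limsup\tau_i\le\tau$. Points of the axis with $0\le t<\tau$ lie in $Z^\circ(u)$, so \eqref{supp} gives $\tau_i\to\tau$. For the first reason again, $\limsup\rho_i(\tau_i)\le\rho(\tau)$. If $\rho(\tau)>0$, then $\tau=L$ and $\{r<\rho(L)\}\subset Z^\circ(u)$, and \eqref{supp} gives $\liminf\rho_i(\tau_i)\ge\rho(\tau)$. Hence $\sigma$ is continuous.

Finally, $\{\sigma>0\}$ and $\{\sigma<0\}$ are non-empty proper open subsets of the connected set $\cC$. Each of them has a boundary point, and there $\sigma=0$. This is (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1}(4), we can choose $(L_j,u_j)\in\cC$ converging to a conical chain $(L,u)$, with the $u_j$ either all strings or all rows. Put $\delta_j=\rho_j(L_j)$ in the first case and $\delta_j=L_j-\tau_j$ in the second. Then $\delta_j\to0^+$ by continuity of $\sigma$. Set
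$$\tilde u_j=u_j(\cdot+L_je),\qquad\tilde u=u(\cdot+Le),\qquad w_j=\delta_j^{-1}\tilde u_j(\delta_j\,\cdot).$$
The functions $w_j$ are admissible, vanish at $(r,t)=(0,\pm1)$, and satisfy $w_j(2,0)>0$. A subsequence converges to some $v$, which is even in $t$ and non-increasing in $|t|$.

Fix $R>0$ and $0<s<L$. By $(F_3)$, \eqref{strong} and \eqref{supp}, we have for large $j$
$$W(w_j,R)=W(\tilde u_j,\delta_jR)\le W(\tilde u_j,s),\qquad W(\tilde u_j,s)\to W(\tilde u,s).$$
Letting $s\to0^+$ and using Proposition \ref{p:cone}, we obtain
\begin{equation}\label{dens}
\limsup_{j\to\infty}W(w_j,R)\le\Theta<|B_1|\qquad\text{for every }R>0 .
\end{equation}
By Lemma \ref{l:hom}, $v\not\equiv0$ and $v$ is admissible. It is monotone on $(-\infty,0]$.

In the case of strings, $v=0$ for $r\le1$. Condition $(A_3)$ for $w_j$ and monotonicity give $v(1+s,0)\ge c_0s$ for $0<s\le1$, so $\rho(0)=1$. In the case of rows, $v$ is harmonic and non-zero in $\{|t|<1\}$, hence positive there, while $v(0,\pm1)=0$. In neither case does the exception in Proposition \ref{p:reg}(1) occur. So $v$ is a classical solution.

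By \eqref{dens}, \eqref{strong} and \eqref{supp}, the non-decreasing function $W(v,\cdot)$ is bounded above by $\Theta$. Thus $(F_3)$ shows that every limit of $R^{-1}v(R\,\cdot)$ as $R\to\infty$ is one-homogeneous. Since $\Theta<|B_1|$, Lemma \ref{l:hom} shows that this limit is not zero, and so it equals $U$. In particular, $v$ depends on $t$, and Proposition \ref{p:reg} gives the stated shape of its zero set. The two cases yield $v_1$ and $v_2$.
\end{proof}

\subsection{Remarks and expectations}

\begin{enumerate}
\item We have proved that $\cC$ is connected, but not that it is a curve. Nor have we proved that it contains only one conical chain, so the two chains in Theorem \ref{t1}(4) might differ. We expect that there is exactly one solution for each value of $\sigma$.

\item For $3\le N\le6$ the cone $U$ is unstable \cite{CJK}. This suggests that $L$ oscillates infinitely often as $\sigma\to0$ in these dimensions. We have no proof of this.

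\item The assumption $N\ge3$ enters through the removability of the axis and the factor $n-1$ in \eqref{stab}. For $N=2$ the equation $\mu(k)=n-1$ has no positive root, and the periodic solutions are those of \cite{BSS,Tr}.
\end{enumerate}

\end{document}
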